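\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\allowdisplaybreaks

\title{Global stability of viscous shocks and composite waves of arbitrary amplitude in the one-dimensional Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the one-dimensional barotropic Navier-Stokes equations with pressure $\rho^\gamma$, $\gamma\ge1$, and with constant viscosity or, more generally, viscosity $\rho^\alpha$, $0\le\alpha\le\gamma-1$. For a viscous shock of any amplitude, we construct a functional which is equivalent to the relative entropy distance to the translates of the profile, and which is nonincreasing along every strong solution. It is obtained by letting each level of the profile move at its own speed. We then prove that, whenever the Riemann problem for the end states has no vacuum, every global strong solution converges uniformly to the corresponding superposition of shifted viscous shocks and rarefaction waves. Neither the waves nor the initial perturbation are assumed to be small.
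\end{abstract}

\section{Introduction}

We consider the compressible Navier-Stokes equations in Lagrangian mass coordinates $(t,x)\in\R_+\times\R$,
\begin{equation}\label{NS}
\p_tv-\p_xu=0,\qquad \p_tu+\p_xp(v)-\p_x\big(\nu(v)\p_xu\big)=0 .
\end{equation}
The unknown $U=(v,u)$ consists of the specific volume $v=1/\rho>0$ and the velocity $u$, and
\begin{equation}\label{laws}
p(v)=v^{-\gamma},\qquad \nu(v)=v^{-1-\alpha},\qquad \gamma\ge1,\quad 0\le\alpha\le\gamma-1 .
\end{equation}
Positive constants in front of $p$ and $\nu$ can be removed by rescaling $t$, $x$ and $u$. The main case is $\alpha=0$, the isentropic or isothermal gas with constant viscosity. The range \eqref{laws} also contains the viscosities of kinetic theory, from hard spheres ($\alpha=\frac{\gamma-1}2$) to Maxwell molecules ($\alpha=\gamma-1$), and the viscous shallow water equations ($\gamma=2$, $\alpha=1$). We prescribe an initial datum $U_0=(v_0,u_0)$ and the far-field condition
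\begin{equation}\label{far}
U(t,x)\longrightarrow U_\pm=(v_\pm,u_\pm)\quad\text{as }x\to\pm\infty .
\end{equation}

Solutions of \eqref{NS}--\eqref{far} are expected to behave for large times like the solution of the inviscid Riemann problem with data $U_\pm$, each shock being replaced by a traveling front; see the survey \cite{Ma}. For scalar conservation laws, results of this kind hold without smallness assumptions, thanks to the maximum principle and to the $L^1$ contraction \cite{IO,FS}. Neither tool is available for \eqref{NS}. Large perturbations of constant states were treated by Kanel' \cite{Ka}, and those of rarefaction waves by Matsumura and Nishihara \cite{MN92}. In the presence of a shock, the known results require either the perturbation or the shock to be small.

The theory of small perturbations begins with Matsumura and Nishihara \cite{MN85}, who considered perturbations of zero mass, with a restriction on the amplitude when $\gamma>1$. Mascia and Zumbrun \cite{MZ} showed that spectral stability implies stability under small localized perturbations. The restriction on the amplitude was removed in \cite{MW,VY,HH}. In particular, Vasseur and Yao \cite{VY} worked with the \emph{effective velocity} of \cite{Ka,Sh,BD},
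\[
w=u-\p_x\Lambda(v),\qquad \Lambda'=\nu,
\]
for which \eqref{NS} becomes
\begin{equation}\label{NSw}
\p_tw+\p_xp(v)=0,\qquad \p_tv-\p_xw-\p_x^2\Lambda(v)=0 .
\end{equation}
Dalibard and Perrin \cite{DP1} used this formulation for the strong fronts generated by the congestion pressure $\ep(v-1)^{-\gamma}$. The perturbations they allow shrink like a power of $\ep$; the limit model was studied in \cite{DP2}.

Large perturbations have been reached for weak shocks. Kang and Vasseur \cite{KV1,KV2} proved that a weighted relative entropy for \eqref{NSw} decreases, up to a time-dependent shift, when the shock is weak, $\gamma>1$ and $0<\alpha\le\gamma\le\alpha+1$; see \cite{EEKO} for $\gamma=1$. This method of $a$-contraction gave the stability of weak composite waves under small perturbations \cite{KVW2,HKK}. Very recently, Zhang and Zhao \cite{ZZ} obtained asymptotic stability for $\alpha=0$, $\gamma>1$ and large $H^1$ perturbations, provided that the amplitude lies below a threshold depending on the perturbation. On the other hand, Blochas and Cheng \cite{BC} showed for $\alpha=\gamma$ that the contraction with a weight of fixed shape fails for strong shocks.

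In this paper we remove both smallness assumptions at once, for all the laws \eqref{laws}. We first exhibit a Lyapunov functional for shocks of any amplitude. We then use it to determine the large-time behavior of \eqref{NS}--\eqref{far} for all end states which do not generate vacuum.

\subsection*{Main results}

Fix a smooth function $U^\sharp=(v^\sharp,u^\sharp)$ with $v^\sharp>0$ and $U^\sharp=U_\pm$ for $\pm x\ge1$. A \emph{strong solution} on $[0,T]$ is a solution of \eqref{NS} such that
\[
U-U^\sharp\in C([0,T];H^1(\R)),\qquad u-u^\sharp\in L^2(0,T;H^2(\R)),\qquad \inf_{[0,T]\times\R}v>0 .
\]
It is \emph{global} if this holds for every $T$. The following statement combines known arguments \cite{Ka,MV,BH}. We include a proof because we need the whole range \eqref{laws} and different end states.

\begin{prop}[Global strong solutions]\label{prop:exist}
Let $U_0-U^\sharp\in H^1(\R)$ and $\inf v_0>0$. If $\alpha>1/2$, assume also that $U_0-U^\sharp\in H^3(\R)$. Then there is a unique global strong solution with initial datum $U_0$.
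\end{prop}

Let $c=\sqrt{-p'}$. We assume from now on that
\begin{equation}\label{novac}
u_+-u_-<\int_{v_-}^\infty c+\int_{v_+}^\infty c,
\end{equation}
which is automatic if $\gamma=1$. This is exactly the condition for the Riemann solution to contain no vacuum \cite[Chapter 17]{Sm}. That solution then consists of a 1-wave from $U_-$ to a state $U_m=(v_m,u_m)$, followed by a 2-wave from $U_m$ to $U_+$. The symmetry
\begin{equation}\label{sym}
(v,u)(t,x)\longmapsto(v,-u)(t,-x)
\end{equation}
exchanges the two families, so we only describe the 2-wave. If $v_m\ge v_+$, it is a rarefaction wave, possibly trivial. If $v_m<v_+$, it is a shock of speed $s>0$, with
\[
s^2=\frac{p(v_m)-p(v_+)}{v_+-v_m},\qquad u_m-u_+=s(v_+-v_m).
\]
In the latter case we set
\begin{equation}\label{gh}
g(k)=s(v_+-k)-\frac{p(k)-p(v_+)}s,\qquad h(k)=u_++\frac{p(k)-p(v_+)}s .
\end{equation}
The traveling front $(\fv,\fu)(x-st)$ is determined, up to translation, by
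\begin{equation}\label{profile}
\Lambda(\fv)'=g(\fv),\qquad v_m<\fv<v_+,\qquad \fu=u_++s(v_+-\fv),
\end{equation}
and its effective velocity is $h(\fv)$.

We shall compare solutions with deformations of this front. Let $\cA$ be the set of continuous functions $\theta:\R\to[v_m,v_+]$ which restrict to an increasing $C^1$ diffeomorphism from some compact interval onto $[v_m,v_+]$, and which are constant on each side of this \emph{transition interval}. The cost of $\theta\in\cA$ is
\begin{equation}\label{P}
\cP(\theta)=\int_\R\Big(z\ln\frac z{g(\theta)}-z+g(\theta)\Big)dx\ \ge0,\qquad z=\p_x\Lambda(\theta),
\end{equation}
where the integrand is zero outside the transition interval. Let $Q'=-p$, and define
\[
Q(v|k)=Q(v)-Q(k)+p(k)(v-k),\qquad \eta(U|\theta)=\tfrac12\big(w-h(\theta)\big)^2+Q(v|\theta),
\]
\begin{equation}\label{F}
\cF(U,\theta)=\int_\R\frac{\eta(U|\theta)}{p(\theta)}\,dx+\frac1s\,\cP(\theta).
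\end{equation}

\begin{thm}[Contraction for shocks of arbitrary amplitude]\label{thm:contr}
Assume that $U_-=U_m$ and $v_m<v_+$. For $U\in U^\sharp+H^1(\R)$ with $\inf v>0$, set
\[
\cL(U)=\inf_{\theta\in\cA}\cF(U,\theta),\qquad \cE(U)=\inf_{X\in\R}\int_\R\eta\big(U\,|\,\fv(\cdot-X)\big)\,dx .
\]
\begin{enumerate}
\item There is a constant $C$, depending only on $v_\pm,\gamma,\alpha$, such that $C^{-1}\cE\le\cL\le C\cE$.
\item For every global strong solution, $t\mapsto\cL(U(t))$ is nonincreasing on $\R_+$.
\end{enumerate}
In particular, $\cE(U(t))\le C^2\cE(U_0)$ for all $t\ge0$.
\end{thm}

Our main result is the following.

\begin{thm}[Global asymptotic stability]\label{thm:main}
Assume \eqref{laws} and \eqref{novac}, and let $U$ be any global strong solution. Then $v$ is bounded above and away from zero on $\R_+\times\R$, and
\begin{equation}\label{conv}
\sup_{x\in\R}\big|U(t,x)-\big(W_1(t,x)+W_2(t,x)-U_m\big)\big|\underset{t\to+\infty}{\longrightarrow}0 .
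\end{equation}
If the $i$-wave is a rarefaction, $W_i$ is the corresponding centered rarefaction wave. If it is a shock of speed $s_i$, with profile $(\fv_i,\fu_i)$, then $W_i(t,x)=(\fv_i,\fu_i)(x-X_i(t))$, where $X_i\in C^1([1,\infty))$ and
\begin{equation}\label{shift}
\lim_{t\to+\infty}\dot X_i(t)=s_i,\qquad \int_1^\infty|\dot X_i-s_i|^2\,dt<\infty .
\end{equation}
\end{thm}

\begin{rem}\leavevmode
\begin{itemize}
\item For constant viscosity, Proposition \ref{prop:exist} and Theorem \ref{thm:main} cover every $\gamma\ge1$, every pair of end states satisfying \eqref{novac}, and every $H^1$ perturbation with $\inf v_0>0$.
\item If $\nu$ is multiplied by a constant $\mu>0$, and $w$ and $\fv$ are modified accordingly, the last inequality of Theorem \ref{thm:contr} holds with the same constant, by scaling.
\item The perturbation need not be integrable, so no conservation law selects a limiting shift. Property \eqref{shift} gives $X_i(t)=s_it+o(\sqrt t)$. We do not claim that $X_i(t)-s_it$ converges, and we obtain no rate in \eqref{conv}.
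\end{itemize}
\end{rem}

\begin{rem}
After replacing $v$ by $v-1$, all the results apply, for every $\ep>0$, to the congestion pressure $\ep(v-1)^{-\gamma}$ with $\nu(v)=\mu(v-1)^{-1-\alpha}$. For $\alpha=0$ this is the lubrication viscosity $\mu/(1-\rho)$ of \cite{LM}. The partially congested fronts of this model are therefore stable under perturbations of any size. Our proof needs $p$ and $\nu$ to be powers of the same quantity, and it does not cover the pair $p=\ep(v-1)^{-\gamma}$, $\nu=\mu/v$ of \cite{DP1}.
\end{rem}

The proofs rest on one exact identity. As in \cite{KV1}, we use a weighted relative entropy in the variables $(v,w)$. Instead of translating the profile, however, we let each of its levels move at its own speed. For $\alpha=0$ the rule is
\[
\p_t\theta+s\,r\,\p_x\theta=0,\qquad r=\frac{p(v)}{p(\theta)} .
\]
The profile is then distorted, and $\cP$ accounts for the distortion. With the weight $1/p(\theta)$, all the terms without a sign cancel, and we find
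\[
-\frac d{dt}\cF(U,\theta)=\int\frac{(\p_xr)^2}{\gamma r}+\frac s2\int r\,\frac{|\p_xp(\theta)|}{p(\theta)^2}\big(w-h(\theta)\big)^2+s\int\Psi(r)\,\p_x\theta,
\]
with $\Psi(r)\ge r\ln r-r+1$. Every integrand is nonnegative, so that neither a Poincar\'e inequality nor an expansion in the amplitude is needed. Shifts depending on the space variables have been used for multidimensional scalar equations \cite{Go,KVW1}. To our knowledge, the transport law above and the functional \eqref{F} are new. Moreover, the levels of a 2-shock always move to the right and those of a 1-shock to the left, so that two waves can be combined without any interaction term.

Section \ref{sec:def} is devoted to the deformed profiles. Section \ref{sec:ent} contains the entropy identity and the proof of Theorem \ref{thm:contr}, and Section \ref{sec:stab} the proof of Theorem \ref{thm:main}. The proofs of a regularity lemma and of Proposition \ref{prop:exist} are deferred to Section \ref{sec:app}.

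\section{Deformed profiles}\label{sec:def}

In this section we show that $\cP$ controls the shape of $\theta$, and we construct the evolution of $\theta$. From now on, subscripts $t$ and $x$ denote derivatives.

\subsection{Preliminaries}

Fix a compact interval $K=[\underline k,\overline k]\subset(0,\infty)$ whose interior contains $v_-$, $v_m$ and $v_+$. For $k,k'\in K$ and all $v>0$,
\begin{gather}
\min(|v-k|,1)^2\le CQ(v|k),\qquad Q(v|k')\le C\big(Q(v|k)+|k-k'|^2\big),\label{Q1}\\
|v-k|+|\Lambda(v)-\Lambda(k)|\le C\big(Q(v|k)^{1/2}+Q(v|k)\big).\label{Q2}
\end{gather}
Indeed, $Q(v|k)$ is comparable to $(v-k)^2$ when $v$ stays in a compact subset of $(0,\infty)$, to $v$ as $v\to\infty$, and to $v^{1-\gamma}$ (or $|\ln v|$ if $\gamma=1$) as $v\to0$. In \eqref{Q2} we also use $\alpha\le\gamma-1$.

The following form of parabolic smoothing is proved in Section \ref{sec:app}.

\begin{lemma}\label{lem:reg}
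Let $M\ge1$, and let $V,Y$ be functions of $x$ with $M^{-1}\le V\le M$ and $\|(V',Y')\|_{H^1}\le M$. Let $U$ be a strong solution on $[\tau,\tau+T]$ such that
\[
M^{-1}\le T\le M,\qquad M^{-1}\le v\le M,\qquad \|(v-V,w-Y)(\tau)\|_{L^2}\le M .
\]
Then $u_x\in C((\tau,\tau+T];H^1)$ and, at time $\tau+T$,
\[
\|(v-V,u-Y)\|_{H^1}+\|u_x\|_{H^1}+\|u_t\|_{L^2}\le C(M).
\]
\end{lemma}

In particular, for any strong solution, $v_t=u_x$ is continuous for $t>0$.

\subsection{The cost of a deformation}

Until the end of Section \ref{ssec:shock}, the 2-wave is a shock. The function $g$ satisfies $g''<0$ and has simple zeros at $v_m$ and $v_+$. In particular $\cP$ is finite on $\cA$. We denote by $k_0$ the point where $g$ is maximal, and we normalize the front by $\fv(0)=k_0$. For $\theta\in\cA$ and $k\in[v_m,v_+]$, let $\xi_k$ be the point of the transition interval where $\theta=k$.

\begin{lemma}\label{lem:P}\leavevmode
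\begin{enumerate}
\item For all $\theta\in\cA$, $\ \|\theta-\fv(\cdot-\xi_{k_0})\|_{L^2}^2\le C\,\cP(\theta)$.
\item For $k\in(v_m,v_+)$, $\ |\xi_k-\xi_{k_0}|\le C_k(1+\cP(\theta))$. Moreover, any subset of $\cA$ on which $\cP$ is bounded is uniformly equicontinuous.
\item There exist $\theta_n\in\cA$ such that $\cP(\theta_n)\to0$ and $\|\theta_n-\fv\|_{L^2}\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Phi$ be the integrand in \eqref{P}. Since $\Phi\ge(\sqrt z-\sqrt{g(\theta)})^2$, we have
\begin{equation}\label{Phi}
|z-g(\theta)|\le\Phi+C\Phi^{1/2},\qquad g(\theta)\le2z+2\Phi .
\end{equation}

1. We may assume that $\xi_{k_0}=0$. For $x>0$, both $\theta$ and $\fv$ lie in $[k_0,v_+]$, where $g'(k)\le-c_0(k-k_0)$ for some $c_0>0$. Hence $d=|\Lambda(\theta)-\Lambda(\fv)|$ satisfies, for some $c_1>0$,
\[
d'\le-c_1(\fv-k_0)\,d+|z-g(\theta)|,\qquad d(0)=0 .
\]
Since $\fv-k_0$ is nonnegative for $x>0$ and bounded away from zero for $x\ge1$, there is $c_2>0$ such that $d\le Ce^{-c_2|\cdot|}*|z-g(\theta)|$ on $x>0$. The same argument applies on $x<0$. By \eqref{Phi} and Young's inequality, $d\le d_1+d_2$ with $d_1,d_2\ge0$ and $\|d_1\|_{L^1}+\|d_2\|_{L^2}^2\le C\cP(\theta)$. As $d$ is bounded, $d^2\le C(d_1+d_2^2)$, and the claim follows.

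2. We have $\int z=\Lambda(v_+)-\Lambda(v_m)$, so \eqref{Phi} gives $\int g(\theta)\le C+2\cP(\theta)$. Between $\xi_k$ and $\xi_{k_0}$ we have $g(\theta)\ge g(k)>0$, which proves the first assertion. If $N\ge e^2g(k_0)$, then $\Phi\ge\frac12z\ln(N/g(k_0))$ on $\{z>N\}$. Thus, for $x<x'$,
\[
0\le\Lambda(\theta(x'))-\Lambda(\theta(x))\le N(x'-x)+\frac{2\cP(\theta)}{\ln(N/g(k_0))},
\]
which proves the second one.

3. Take $\theta_n=\fv$ on $[-n,n]$, and continue it by its tangent lines until they reach $v_m$ and $v_+$. Let $a_n=v_+-\fv(n)$. On the right affine piece, $z$ is comparable to $a_n$, $g(\theta_n)$ is comparable to $v_+-\theta_n$, and the length is comparable to $1$. This piece therefore contributes $O(a_n)$ to $\cP(\theta_n)$. The left piece is similar, and $\Phi=0$ on $[-n,n]$. The $L^2$ convergence follows from the exponential convergence of $\fv$ to its limits.
\end{proof}

\subsection{Transport of the profile}

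We set
\begin{equation}\label{b}
\delta=\frac\alpha\gamma\in\Big[0,1-\frac1\gamma\Big],\qquad b(r)=\frac{\delta+r^{1+\delta}}{1+\delta},
\end{equation}
so that $b(1)=1$, $b'(r)=r^\delta$, and $b(r)=r$ when $\alpha=0$. Given a solution $U$, we let $\theta$ evolve according to
\begin{equation}\label{transp}
\theta_t+s\,b(r)\,\theta_x=0,\qquad r=\frac{p(v)}y,\qquad y=p(\theta).
\end{equation}

\begin{lemma}\label{lem:transp}
Let $U$ be a global strong solution, $t_0>0$ and $\theta_0\in\cA$. There is a locally Lipschitz solution $\theta$ of \eqref{transp} on $[t_0,\infty)\times\R$ with $\theta(t_0)=\theta_0$ and $\theta(t)\in\cA$ for all $t$. The points $\xi_k(t)$ are $C^1$ in $(t,k)$ and satisfy $\p_t\xi_k=s\,b(r)(t,\xi_k)>0$. The function $t\mapsto\cP(\theta(t))$ is locally absolutely continuous, and
\begin{equation}\label{dP}
\frac1s\frac d{dt}\cP(\theta)=-\int b(r)_x\,z-\frac1s\int\big(b(r)-1\big)|y_x|+s\int\big(b(r)-1\big)\theta_x .
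\end{equation}
\end{lemma}

\begin{proof}
Since $v$ is $C^1$ in $t$ but only $H^1$ in $x$, we parametrize the characteristics by $x$. For $k\in[v_m,v_+]$, consider
\[
\frac{dT_k}{dx}=H(T_k,x,k),\qquad T_k(\xi_k(t_0))=t_0,\qquad H(t,x,k)=\frac1{s\,b\big(p(v(t,x))/p(k)\big)} .
\]
For $t>0$ the functions $H$, $\p_tH$ and $\p_kH$ are continuous, and $\p_kH<0$. On bounded time intervals, $H$ lies between two positive constants. Hence $T_k(x)$ is $C^1$ in $(x,k)$, increases with $x$, and reaches every value in $[t_0,\infty)$. The derivative $\p_kT_k$ solves
\[
\frac d{dx}\p_kT_k=\p_tH\,\p_kT_k+\p_kH
\]
with initial value $-H\,\p_k\xi_k(t_0)<0$, so it remains negative. Therefore $\xi_k(t):=T_k^{-1}(t)$ is $C^1$ in $(t,k)$, with $\p_k\xi_k>0$. We define $\theta$ by $\theta(t,\xi_k(t))=k$ and extend it by constants. This solves \eqref{transp}.

The function $b(r)$ is bounded in $H^1_{\rm loc}(\R)$, locally uniformly in time. We may thus differentiate the integral equation for $\xi_k$ with respect to $k$, and obtain, for almost every $k$,
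\[
\p_t\ln\p_k\xi_k=s\,b(r)_x(t,\xi_k).
\]
Since $z(t,\xi_k)=\nu(k)/\p_k\xi_k$, a change of variables gives
\[
\cP(\theta)=\int_{v_m}^{v_+}\nu(k)\Big(\ln\frac{\nu(k)}{g(k)}-1-\ln\p_k\xi_k\Big)dk+\int g(\theta)\,dx .
\]
Consequently $\frac d{dt}\cP=-s\int b(r)_xz-s\int b(r)\,g(\theta)_x$. It remains to observe that $\int g(\theta)_x=0$ and $g(\theta)_x=|y_x|/s-s\theta_x$.
\end{proof}

\section{Entropy estimates for large solutions}\label{sec:ent}

We treat a 2-shock and a 2-rarefaction separately on a half-line, and then put the two families together. Throughout, $U$ is a global strong solution.

\subsection{The entropy identity for a shock}\label{ssec:shock}

Define
\[
\ell(r)=\int_1^rq^{-1/\gamma}dq,\qquad \Psi(r)=b(r)\ell(r)-b(r)+1,\qquad N(r)=\int_1^r(r-q)\,q^{\delta-1}dq .
\]
The function $N$ is nonnegative, and it is comparable to $(r-1)^2$ on compact subsets of $(0,\infty)$.

\begin{lemma}\label{lem:sign}
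For all $r>0$, we have $b(r)-r=\delta N(r)\ge0$ and $\Psi(r)\ge r^\delta N(r)\ge0$.
\end{lemma}

\begin{proof}
The first identity is Taylor's formula at $r=1$. Since $\delta-1\le-1/\gamma$, we have $\ell(r)\ge\ell_0(r):=\int_1^rq^{\delta-1}dq$, both for $r\ge1$ and for $r\le1$. Thus $\Psi\ge b\ell_0-b+1$. If $\delta=0$, the right-hand side equals $r\ln r-r+1=N(r)$. If $\delta>0$, it equals
\[
\frac{b\,r^\delta-(1+\delta)b+\delta}\delta=r^\delta\,\frac{b-r}\delta=r^\delta N(r).\qedhere
\]
\end{proof}

\begin{prop}[Entropy identity]\label{prop:id}
Let $\theta$ be given by Lemma \ref{lem:transp}, and let $x_0$ lie to the left of the transition interval of $\theta_0$. Set
\[
\chi=1+\frac{s\,(w-h(\theta))}y,\qquad J=(r-1)\big(u-h(\theta)\big).
\]
Then, for almost every $t>t_0$,
\begin{equation}\label{id}
\frac d{dt}\Big[\int_{x_0}^\infty\frac{\eta(U|\theta)}y\,dx+\frac1s\cP(\theta)\Big]+\cD_S=J(t,x_0),
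\end{equation}
where the bracket is locally absolutely continuous and
\begin{equation}\label{DS}
\cD_S=\int_{x_0}^\infty\Big\{\frac{r_x^2}{\gamma\,r\,v^\alpha}+\frac{|y_x|}{2s}\Big[r(\chi-1)^2+\big(b(r)-r\big)(\chi^2+1)\Big]+s\,\Psi(r)\,\theta_x\Big\}dx .
\end{equation}
All the terms in \eqref{DS} are nonnegative.
\end{prop}

\begin{proof}
Write $b=b(r)$, $\omega=w-h(\theta)$ and $e=\eta(U|\theta)/y$. We regard $e$ as a function of $(v,w,y)$. We have $\p_yh(\theta)=1/s$ and $\p_yQ(v|\theta)=v-\theta$. Since $v=\theta r^{-1/\gamma}$, we also have $Q(v)-Q(\theta)=y\theta\,\ell(r)/\gamma$. Hence
\[
\p_we=\frac\omega y,\qquad \p_ve=1-r,\qquad
\p_ye=-\frac{\omega^2}{2y^2}-\frac\omega{sy}-\frac{Q(v)-Q(\theta)}{y^2}=-\frac{\chi^2-1}{2s^2}-\frac{\theta\,\ell(r)}{\gamma y}.
\]
The derivatives $w_t=-p(v)_x$ and $v_t=u_x$ belong to $C(\R_+;L^2)$, and $y_t=-sb\,y_x$ is locally bounded with compact support in $x$. The chain rule therefore applies. Using $p(v)=ry$, we get
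\begin{align*}
e_t&=-\omega\Big(r_x+r\frac{y_x}y\Big)-(r-1)u_x-sb\,y_x\,\p_ye,\\
J_x&=r_x\big(u-h(\theta)\big)+(r-1)u_x-(r-1)\frac{y_x}s .
\end{align*}
We add these equalities and use
\[
u-h(\theta)-\omega=\Lambda(v)_x,\qquad \frac{r\omega}y+\frac{r-1}s=\frac{r\chi-1}s,\qquad -y_x=|y_x|=\frac{\gamma y}\theta\,\theta_x .
\]
This yields
\begin{equation}\label{loc}
e_t+J_x=r_x\Lambda(v)_x+\frac{|y_x|}s\Big[r\chi-1-\frac b2(\chi^2-1)\Big]-s\,b\,\ell(r)\,\theta_x .
\end{equation}
Next, $v^{-\alpha}=\theta^{-\alpha}r^\delta$, so that
\[
\Lambda(v)_x=v^{-\alpha}\Big(\frac{\theta_x}\theta-\frac{r_x}{\gamma r}\Big)=r^\delta z-\frac{r_x}{\gamma rv^\alpha},
\qquad\text{whence}\qquad
r_x\Lambda(v)_x=b_x\,z-\frac{r_x^2}{\gamma rv^\alpha}.
\]
We integrate \eqref{loc} over $(x_0,\infty)$, where $J$ vanishes at infinity. This half-line contains the transition interval at all times, because the levels move to the right. We then add \eqref{dP}. The two terms $\pm\int b_xz$ cancel. The coefficient of $\theta_x$ becomes $-s(b\ell-b+1)=-s\Psi$, and that of $|y_x|/s$ becomes
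\[
r\chi-\frac b2(\chi^2+1)=-\frac12\Big[r(\chi-1)^2+(b-r)(\chi^2+1)\Big].
\]
This is \eqref{id}. The signs follow from Lemma \ref{lem:sign}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:contr}]
By \eqref{Q1}, for any two functions $\theta,\tilde\theta$ with values in $[v_m,v_+]$,
\[
\eta(U|\tilde\theta)\le C\big(\eta(U|\theta)+|\theta-\tilde\theta|^2\big).
\]
With the first item of Lemma \ref{lem:P}, this gives $\cE\le C\cL$. With the third item, applied to a translate of $\fv$, it gives $\cL\le C\cE$.

Since $U_-=U_m$, we may let $x_0\to-\infty$ in the time-integrated form of \eqref{id}, and the boundary term disappears. Thus $\cL(U(t))\le\cF(U(t_0),\theta_0)$ whenever $0<t_0\le t$ and $\theta_0\in\cA$. The right-hand side is continuous in $t_0$, so this also holds for $t_0=0$. We conclude by taking the infimum over $\theta_0$.
\end{proof}

\subsection{The estimate for a rarefaction}

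Assume now that $v_m\ge v_+$. The 2-wave is $W_2(t,x)=R(\lambda_0(x/t))$, where $\lambda_0$ is the projection of $\R$ onto $[c(v_m),c(v_+)]$ and $R=(R_1,R_2)$ is defined by
\[
c(R_1(\lambda))=\lambda,\qquad R_2'(\lambda)=-\lambda R_1'(\lambda)>0,\qquad R(c(v_m))=U_m .
\]
As in \cite{MN92}, we compare $U$ with a smooth approximation of this wave and use its expansive character. Let $\varphi$ be a smooth even probability density supported in $\{|\zeta|\le c(v_m)/2\}$. For $t\ge1$, set
\begin{equation}\label{rar}
\lambda(t,x)=\int\lambda_0\Big(\frac xt-\frac\zeta{\sqrt t}\Big)\varphi(\zeta)\,d\zeta,\qquad (\bar v,\bar w)=R(\lambda).
\end{equation}
Then $(\bar v,\bar w)=U_m$ for $x\le c(v_m)t/2$, and $|(\bar v,\bar w)-W_2|\le Ct^{-1/2}$. We have $0\le\lambda_x\le1/t$, and $\lambda_x$ is supported in an interval of length $O(t)$. Furthermore $|\lambda_{xx}|\le Ct^{-3/2}$ and
\[
\lambda_t+\lambda\lambda_x=\frac1t\int\lambda_0'\Big(\frac xt-\frac\zeta{\sqrt t}\Big)\Big(\lambda-\frac xt+\frac\zeta{2\sqrt t}\Big)\varphi(\zeta)\,d\zeta=O(t^{-3/2}).
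\]
Outside two intervals of length $O(\sqrt t)$ around the edges of the fan, $\lambda$ is constant or equal to $x/t$, so these last two quantities vanish there. The errors
\[
(f_1,f_2):=\big(\bar v_t-\bar w_x,\ \bar w_t+p(\bar v)_x\big)=R'(\lambda)(\lambda_t+\lambda\lambda_x)
\]
therefore satisfy
\begin{equation}\label{err}
\|S(t)\|_{L^2}+\|S(t)\|_{L^\infty}\le Ct^{-5/4},\qquad S:=|f_1|+|f_2|+|\bar v_{xx}|+\bar v_x^2 .
\end{equation}
Finally, let $G$ be a primitive of $\sqrt{-p'\nu}\,\mathbf 1_K$. It is bounded and Lipschitz.

\begin{lemma}\label{lem:rar}
Set $\bar\eta=\frac12(w-\bar w)^2+Q(v|\bar v)$ and $\cD_R=\int_0^\infty\big((G(v)-G(\bar v))_x\big)^2dx$. For almost every $t>1$,
\[
\frac d{dt}\int_0^\infty\bar\eta+\cD_R\le\big[(p(v)-p(v_m))(u-u_m)\big](t,0)+Ct^{-5/4}\Big(1+\int_0^\infty\bar\eta\Big).
\]
\end{lemma}

\begin{proof}
We write $p,\Lambda,G$ for the values at $v$, and $\bar p,\bar\Lambda,\bar G$ for those at $\bar v$. The equations give
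\[
\bar\eta_t+\big[(p-\bar p)(u-\bar w)\big]_x=(p-\bar p)_x\Lambda_x-\bar w_x\big[p-\bar p-p'(\bar v)(v-\bar v)\big]+p'(\bar v)(v-\bar v)f_1-(w-\bar w)f_2 .
\]
The second term on the right is nonpositive, because $\bar w_x\ge0$ and $p$ is convex. For the first one we use $p_x\Lambda_x\le-G_x^2$ and $\bar p_x\bar\Lambda_x=-\bar G_x^2$. Since $\bar v_x$ has compact support in $(0,\infty)$,
\begin{align*}
\int_0^\infty(p-\bar p)_x\Lambda_x&\le\int_0^\infty\big(\bar G_x^2-G_x^2\big)+\int_0^\infty\bar p_{xx}(\Lambda-\bar\Lambda)\\
&=-\cD_R+2\int_0^\infty\bar G_{xx}(G-\bar G)+\int_0^\infty\bar p_{xx}(\Lambda-\bar\Lambda).
\end{align*}
By \eqref{Q2}, the last two integrals and those containing $f_1,f_2$ are bounded by $C\int_0^\infty S(\bar\eta^{1/2}+\bar\eta)$. We conclude with \eqref{err}.
\end{proof}

\subsection{Superposition of the two waves}

For $t\ge1$ and $x\ge0$, we define a reference state $(\bar v,\bar w)$ and two nonnegative functions $\cF_+(t)$, $\cD_+(t)$ as follows.
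\begin{itemize}
\item If the 2-wave is a shock, we apply Lemma \ref{lem:transp} with $t_0=1$ and with some $\theta_0$ whose transition interval lies in $(0,\infty)$. We set $(\bar v,\bar w)=(\theta,h(\theta))$. We let $\cF_+$ be the bracket in \eqref{id} and $\cD_+=\cD_S$, with $x_0=0$.
\item If it is a rarefaction, we use \eqref{rar}, and we set $\cF_+=p(v_m)^{-1}\int_0^\infty\bar\eta$ and $\cD_+=p(v_m)^{-1}\cD_R$.
\end{itemize}
In both cases $(\bar v,\bar w)=U_m$ near $x=0$, and
\[
\frac d{dt}\cF_++\cD_+\le J_0+Ct^{-5/4}(1+\cF_+),\qquad J_0=\Big[\Big(\frac{p(v)}{p(v_m)}-1\Big)(u-u_m)\Big](t,0).
\]
The symmetry \eqref{sym} provides $(\bar v,\bar w)$ on $x\le0$, together with functions $\cF_-,\cD_-$ which satisfy the same inequality with $-J_0$ in place of $J_0$. The fluxes cancel in the sum, and Gronwall's lemma gives the following bounds.

\begin{prop}\label{prop:glob}
With $\cD=\cD_++\cD_-$, we have
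\begin{equation}\label{glob}
\sup_{t\ge1}\int_\R\big[(w-\bar w)^2+Q(v|\bar v)\big]dx+\int_1^\infty\cD\,dt<\infty .
\end{equation}
For each shock, $\cP(\theta(t))$ is bounded on $[1,\infty)$.
\end{prop}

\section{Asymptotic stability}\label{sec:stab}

We now prove Theorem \ref{thm:main}. In this section, constants may depend on the solution but not on time. The functions $\bar v(t)$ and $\bar w(t)$ are continuous, and monotone on each half-line. Their total variations are independent of $t$, and $\bar v$ stays in a compact subset of the interior of $K$.

\subsection*{Uniform bounds}

We first claim that
\begin{equation}\label{sup}
\min\big(\|(v-\bar v)(t)\|_{L^\infty},1\big)^4\le C\,\cD(t),\qquad t\ge1 .
\end{equation}
On each half-line, let $f=\min(|r-1|,1/2)$ in the case of a shock and $f=|G(v)-G(\bar v)|$ in the case of a rarefaction. Then $f$ is comparable to $\min(|v-\bar v|,1)$, so $\|f\|_{L^2}\le C$ by \eqref{Q1} and \eqref{glob}. Moreover $\|f_x\|_{L^2}^2\le C\cD$. Hence \eqref{sup} follows from $\|f\|_{L^\infty}^2\le2\|f\|_{L^2}\|f_x\|_{L^2}$.

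Thus $v(t)$ takes its values in $K$ whenever $\cD(t)$ is small. The next lemma deals with the remaining times.

\begin{lemma}\label{lem:persist}
There is $\tau_0\in(0,1]$ such that, if $\tau\ge1$ and $v(\tau,\cdot)$ takes its values in $K$, then $\underline k/2\le v\le2\overline k$ on $[\tau,\tau+\tau_0]\times\R$.
\end{lemma}

\begin{proof}
Suppose that these bounds hold on $[\tau,t]\times\R$, with $t\le\tau+1$. Let $\psi$ solve the backward equation $\psi_t+(\nu(v)\psi_x)_x=0$ on $[\tau,t]$, where $\psi(t)$ is a smooth, compactly supported probability density. Then $\psi$ remains a probability density. Nash's estimate \cite{Na} states that $\|\psi(t-a)\|_{L^\infty}\le Ca^{-1/2}$, where $C$ depends only on the ellipticity constants. Hence $\|\psi(t-a)\|_{L^2}^2\le Ca^{-1/2}$, and the energy inequality gives
\[
\int_{t-2a}^{t-a}\|\psi_x\|_{L^2}\le a^{1/2}\Big(\int_{t-2a}^{t-a}\|\psi_x\|_{L^2}^2\Big)^{1/2}\le Ca^{1/4}.
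\]
Summing over $a=2^{-j}(t-\tau)$, $j\ge1$, we get $\int_\tau^t\|\psi_x\|_{L^2}\le C(t-\tau)^{1/4}$. By \eqref{NSw},
\[
\int(v\psi)(t)-\int(v\psi)(\tau)=\int_\tau^t\!\!\int\big[\bar w_x\psi-(w-\bar w)\psi_x\big].
\]
Since $\|\bar w_x\|_{L^1}$ and $\|w-\bar w\|_{L^2}$ are bounded, the right-hand side is $O((t-\tau)^{1/4})$. Also $\int(v\psi)(\tau)\in K$. As $\psi(t)$ is arbitrary, $v(t,x)$ lies within $C(t-\tau)^{1/4}$ of $K$ for every $x$. The lemma follows by a continuity argument, because $v\in C(\R_+;L^\infty)$.
\end{proof}

Since $\cD$ is integrable, for $t$ large every interval $[t-\tau_0,t]$ contains a time at which $v$ takes its values in $K$. Hence $v$ is bounded above and away from zero on $\R_+\times\R$.

For $\tau\ge1$, we now apply Lemma \ref{lem:reg} on $[\tau,\tau+1]$, taking for $(V,Y)$ the convolution of $(\bar v,\bar w)(\tau)$ with a fixed mollifier. The bound on the total variation controls both $\|(V',Y')\|_{H^1}$ and $\|(V,Y)-(\bar v,\bar w)(\tau)\|_{L^2}$. By \eqref{glob}, the hypotheses of the lemma therefore hold uniformly in $\tau$, and
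\begin{equation}\label{unif}
\sup_{t\ge2}\Big(\|u-\bar w\|_{L^2}+\|v_x\|_{L^2}+\|u_x\|_{H^1}+\|u_t\|_{L^2}\Big)<\infty .
\end{equation}
In particular, $U$ is bounded and uniformly continuous on $[2,\infty)\times\R$.

\subsection*{Long-time behavior}

\emph{Step 1: convergence to the reference state.} The pair $(\bar v,\bar w)$ is also uniformly continuous. This is clear for a rarefaction. For a shock, uniform continuity in $x$ follows from Lemma \ref{lem:P} and the bound on $\cP$. It extends to the time variable because the speeds $s\,b(r)$ of the levels are now known to lie between two positive constants. This last fact also shows that $(\bar v,\bar w)=U_m$ for $|x|\le c_0(t-1)$, with some $c_0>0$.

The function $t\mapsto\|(v-\bar v)(t)\|_{L^\infty}$ is thus bounded and uniformly continuous. Its fourth power is integrable by \eqref{sup}. Hence
\begin{equation}\label{vconv}
\|(v-\bar v)(t)\|_{L^\infty}\longrightarrow0 .
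\end{equation}

\emph{Step 2: the shift.} If the 2-wave is a shock, we set $X_2=\xi_{k_0}$. By \eqref{vconv}, $r\to1$ uniformly on $x\ge0$. Together with Lemma \ref{lem:P}, this gives
\begin{equation}\label{levels}
\sup_k|\p_t\xi_k(t)-s|\longrightarrow0,\qquad \sup_{t\ge1}|\xi_k(t)-X_2(t)|<\infty\quad\text{for each }k\in(v_m,v_+).
\end{equation}
Fix $k_1\in(k_0,v_+)$. For $k\in[k_0,k_1]$,
\[
|\dot X_2-s|^2\le C|r(t,X_2)-1|^2\le C|r(t,\xi_k)-1|^2+C\int_0^\infty r_x^2 .
\]
Averaging over $k$ and using Lemma \ref{lem:sign}, we obtain
\[
|\dot X_2-s|^2\le C\int_0^\infty\big[(r-1)^2\theta_x+r_x^2\big]\le C\,\cD .
\]
This proves \eqref{shift} for $i=2$.

\emph{Step 3: identification of the limits.} Let $t_n\to\infty$ and $x_n\ge0$. By Ascoli's theorem and \eqref{vconv}, along a subsequence,
\[
(v,u,\bar v,\bar w)(t_n+\cdot,x_n+\cdot)\longrightarrow(v^\infty,u^\infty,v^\infty,\bar w^\infty)
\]
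locally uniformly on $\R^2$. Writing the viscous term as $\p_x\p_t\Lambda(v)$, we see that $(v^\infty,u^\infty)$ solves \eqref{NS} in the sense of distributions. By \eqref{unif} and Fatou's lemma,
\begin{equation}\label{L2lim}
(u^\infty-\bar w^\infty)(t)\in L^2(\R)\quad\text{for every }t .
\end{equation}

Suppose first that the 2-wave is a rarefaction, or that it is a shock and $|x_n-X_2(t_n)|\to\infty$. By \eqref{rar} or \eqref{levels}, the pair $(v^\infty,\bar w^\infty)$ is constant and equal to $\lim W_2(t_n,x_n)$. The first equation of \eqref{NS} gives $u^\infty_x=0$, and \eqref{L2lim} gives $u^\infty=\bar w^\infty$. Thus $(U-W_2)(t_n,x_n)\to0$.

Suppose next that the 2-wave is a shock and that $x_n=X_2(t_n)$. By \eqref{levels}, $v^\infty(t,x)=\phi(x-st)$, where $\phi$ is continuous and nondecreasing, with $\phi(0)=k_0$, $\phi(-\infty)=v_m$ and $\phi(+\infty)=v_+$. The first equation of \eqref{NS} shows that $u^\infty+sv^\infty$ is independent of $x$. Since $\bar w^\infty\to u_+$ as $x\to+\infty$, \eqref{L2lim} forces
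\[
u^\infty=u_++s(v_+-v^\infty).
\]
The second equation of \eqref{NS} now says that the distribution $\Lambda(\phi)'-g(\phi)$ is a constant. This constant is zero, because $\Lambda(\phi)$ is bounded and $g(\phi)$ vanishes at infinity. Hence $\phi=\fv$, and $U(t_n,X_2(t_n)+\cdot)\to(\fv,\fu)$ locally uniformly.

Any sequence $(t_n,x_n)$ with $t_n\to\infty$ and $x_n\ge0$ has a subsequence which either falls under the first case, or for which $x_n-X_2(t_n)$ is bounded. Therefore $\sup_{x\ge0}|U-W_2|\to0$. By symmetry, \eqref{shift} holds for a 1-shock and $\sup_{x\le0}|U-W_1|\to0$. Finally, $W_1\to U_m$ uniformly on $x\ge0$ and $W_2\to U_m$ uniformly on $x\le0$. This gives \eqref{conv} and completes the proof of Theorem \ref{thm:main}.\qed

\section{Proofs of Lemma \ref{lem:reg} and Proposition \ref{prop:exist}}\label{sec:app}

Given reference functions $V(x)$ and $Y(t,x)$, we set $P=p(V)$ and
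\[
E_u=\int\tfrac12(u-Y)^2+Q(v|V),\qquad E_w=\int\tfrac12(w-Y)^2+Q(v|V).
\]
Integrating by parts, we find
\begin{align}
\dot E_u&=-\int(u-Y)(Y_t+P_x)-\int(p(v)-P)Y_x-\int\nu(v)u_x(u_x-Y_x),\label{Eu}\\
\dot E_w&=-\int(w-Y)(Y_t+P_x)-\int(p(v)-P)Y_x+\int(p(v)-P)_x\Lambda(v)_x .\label{Ew}
\end{align}

\subsection{Parabolic smoothing}

We prove Lemma \ref{lem:reg}. Here $Y_t=0$, the constants depend only on $M$, $\gamma$ and $\alpha$, and $\|\cdot\|$ is the $L^2$ norm.

By \eqref{Ew} and Gronwall's lemma, $E_w$ and $\int_\tau^{\tau+T}\|v_x\|^2$ are bounded. Since $u-w=\nu(v)v_x$, there is $\tau_1\le\tau+T/4$ such that $E_u(\tau_1)\le C$. By \eqref{Eu}, $E_u$ and hence $\|v_x\|$ are bounded after $\tau_1$, and $\int_{\tau_1}^{\tau+T}\|u_x\|^2\le C$.

The function $f=\nu(v)u_x-p(v)+P$ belongs to $C_tL^2\cap L^2_tH^1$. It satisfies $f_x=u_t+P_x$ and
\[
\frac{f_t}{\nu(v)}-f_{xx}=F,\qquad F=-P_{xx}+\frac{\big(\nu'(v)u_x-p'(v)\big)u_x}{\nu(v)}\in L^2_tL^2 .
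\]
We test this equation against $f$. Using $|u_x|\le C(|f|+|v-V|)$ and $\|f\|_{L^3}^3\le C\|f\|^{5/2}\|f_x\|^{1/2}$, we get
\[
\frac d{dt}\int\frac{f^2}{\nu(v)}+\|f_x\|^2\le C\big(1+\|f\|^2\big)^2 .
\]
Since $\int_{\tau_1}^{\tau+T}\|f\|^2\le C$, Gronwall's lemma bounds $\|f\|$ and $\int\|f_x\|^2$ after some time $\tau_2\le\tau+T/2$.

Starting from any time at which $f\in H^1$, the linear equation above has a solution in $H^1_tL^2\cap L^2_tH^2$. This solution coincides with $f$ by the energy estimate, because $\p_t\nu(v)\in L^1_tL^\infty$. Thus $f$ is continuous with values in $H^1$ for $t>\tau$. Testing against $f_t$ gives, after $\tau_2$,
\[
\frac d{dt}\|f_x\|^2\le C\|F\|^2\le C\big(1+\|f_x\|^2\big).
\]
Hence $\|f(\tau+T)\|_{H^1}\le C$. The lemma follows from $u_x=(f+p(v)-P)/\nu(v)$ and $u_t=f_x-P_x$.\qed

\subsection{Global existence}

We prove Proposition \ref{prop:exist}. By the classical local theory (see \cite{So,MV}), a unique strong solution exists on a time interval whose length depends only on $\|U_0-U^\sharp\|_{H^1}$ and $\inf v_0$. Suppose that the maximal time $T^*$ is finite. By Lemma \ref{lem:reg} with $(V,Y)=U^\sharp$, we reach a contradiction once $v$ is bounded above and away from zero on $[0,T^*)\times\R$.

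\emph{Entropy bounds.} Let $\mathsf x(t,x)$ be the Eulerian position, defined by $\mathsf x_x=v$, $\mathsf x_t=u$ and $\mathsf x(0,0)=0$. We take $V=v^\sharp(x)$ and $Y=u^\sharp(\mathsf x(t,x))$. The derivatives of $Y$ are supported in the interval $I(t)=\{|\mathsf x|\le1\}$, for which $\int_Iv\,dx=2$. They satisfy $|Y_x|\le Cv$ and $|Y_t|\le C(1+|u-Y|)$. Moreover
\[
\int_I\big(1+v\,p(v)+v^2\nu(v)\big)\le C\int_I\big(v+Q(v|V)\big)\le C(1+E_u).
\]
The last term of \eqref{Eu} is at most $\frac14\int\nu(v)Y_x^2$. The last term of \eqref{Ew} is at most $C+\int P_{xx}(\Lambda(v)-\Lambda(V))$, which is controlled by \eqref{Q2}. Altogether, $\dot E_u+\dot E_w\le C(1+E_u+E_w)$. Hence, on $[0,T^*)$,
\[
\int Q(v|V)+\|\Lambda(v)_x\|_{L^2}\le C .
\]

\emph{Pointwise bounds.} Every unit interval contains a point where $C^{-1}\le v\le C$. Hence $\Lambda(v)$ is bounded. Since $\Lambda(0^+)=-\infty$, we get $v\ge\underline v$ for some $\underline v>0$. Also
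\[
\int_x^{x+1}v^{-1/2-\alpha}|v_x|\le\Big(\int_x^{x+1}v\Big)^{1/2}\|\Lambda(v)_x\|_{L^2}\le C,
\]
which bounds $v$ from above when $\alpha\le1/2$. This is the argument of Kanel' \cite{Ka}.

If $\alpha>1/2$, we use the one-sided estimate of Burtea and Haspot \cite{BH}. We have
\[
w_t=\kappa(v)(u-w),\qquad \kappa(v)=-\frac{p'(v)}{\nu(v)}=\gamma v^{\alpha-\gamma}.
\]
Initially $w_x\in L^2\cap L^\infty$, and this ordinary differential equation propagates the regularity $w-u^\sharp\in H^1$. Let $B(v)=\int_{\underline v}^v\kappa\ge0$. Since $\kappa'\le0$,
\[
\big(w_x-B(v)\big)_t=-\kappa(v)w_x+\kappa'(v)\nu(v)v_x^2\le-\kappa(v)\big(w_x-B(v)\big).
\]
Therefore $w_x\le C+B(v)\le Cv$. By \eqref{NSw}, $v_t-(\nu(v)v_x)_x\le Cv$, and the maximum principle gives $v\le e^{CT^*}\sup v_0$.\qed

\end{document}
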